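\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title[The dimension of the Weierstrass graph]{The Hausdorff dimension of the Weierstrass graph:\\ a short proof by disjoint translates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof of Shen's theorem that the graph of $\sum_{n\ge0}\lambda^n\cos(2\pi b^nx)$ has Hausdorff dimension $2+\log\lambda/\log b$ for every integer $b\ge2$ and every $\lambda\in(1/b,1)$. The proof treats all parameters at once. It uses no ergodic theory, entropy, projection theorem or numerical estimate. With another half page it gives the dichotomy of Ren and Shen for all real analytic periodic functions.
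\end{abstract}

\maketitle

\section{Introduction}

Let $b\ge2$ be an integer, let $1/b<\lambda<1$, and let $\phi:\R\to\R$ be real analytic and $1$-periodic. Put
\[
W(x)=\sum_{n=0}^\infty\lambda^n\phi(b^nx),\qquad D=2+\frac{\log\lambda}{\log b}.
\]

\begin{theorem}[Shen \cite{Shen}]\label{main}
If $\phi(x)=\cos 2\pi x$, then the graph of $W$ has Hausdorff dimension $D$.
\end{theorem}

\subsection*{Previous work}
Kaplan, Mallet-Paret and Yorke \cite{KMY} showed that the box dimension is $D$. Hunt \cite{Hunt} obtained the Hausdorff dimension after inserting random phases. Ledrappier \cite{Led} used Ledrappier--Young theory to reduce Theorem~\ref{main} to a statement about the distribution of the slopes of strong unstable manifolds. Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} combined this with Tsujii's transversality criterion \cite{Tsu} to prove the theorem for $\lambda$ above a threshold $\lambda_b<1$. Keller \cite{Kel} gave a more elementary proof of their result.

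The following works cover the whole range of $\lambda$.
\begin{itemize}
\item Shen \cite{Shen} uses Ledrappier's reduction and a weighted form of Tsujii's criterion. He verifies the criterion by numerical estimates, separately for $b=2,3,4,5$ and $b\ge6$.
\item Ren and Shen \cite{RS} treat every real analytic $\phi$ (Theorem~\ref{analytic} below). They use Ledrappier--Young theory and Hochman's inverse theorem for entropy \cite{Hoch}.
\item Li, Pan, Tong and Xu \cite{LPTX} extend this to $\phi\in C^r$, $r>1$, through a theorem on surface repellers. They use Ledrappier--Young theory and a sumset theorem of Wu.
\item The recent preprint \cite{New} states an analytic dichotomy on every interval. It also reports an AI-assisted, Lean-formalized proof by Iuzhakov for cosine series with real bases and arbitrary phases. I have not had access to the proofs in these last two works, and make no comparison with them.
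\end{itemize}

\subsection*{What is new}
The contribution of this paper is the proof. It occupies Section~\ref{proof}, has no case distinctions on $b$ or $\lambda$, and uses none of the results above, not even Ledrappier's reduction. Beyond basic analysis it needs only the energy criterion \cite[Theorem 4.13]{Fal}: \emph{if a compact set $X\subset\R^2$ carries a finite nonzero Borel measure $\mu$ with $\iint|z-z'|^{-\sigma}\,d\mu(z)\,d\mu(z')<\infty$, then $\dim_H X\ge\sigma$.} We do not treat non-integer $b$, and we neither need nor reprove the absolute continuity of the SRB measure established in \cite{Shen}.

Here is the idea. To bound the energy, we must show that the set $E$ of points $x$ at which $W(x+h)-W(x)$ lies in a given interval of length $|h|$ is small. We do this by finding many disjoint translates of $E$ in the circle. If $\tau$ is a $b$-adic rational, then $F(x)=W(x+\tau)-W(x)$ is smooth. If $x$ and $x+\tau$ both lie in $E$, then $|F(x+h)-F(x)|\le|h|$, which is impossible when $F'(x)$ is large and $h$ is small. We restrict the digits of $\tau$ so that the rescaled derivatives $F'$ form a family of box dimension slightly less than $1$. Such a family is too small for its zeros to fill an interval. So, after discarding a set of $x$ that does not depend on $h$, all these derivatives are large simultaneously. The restriction still leaves almost $|h|^{1-D}$ translates, which is the number needed.

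Several ingredients have precedents. The energy criterion is used as in \cite{Hunt}. The smoothness of $F$ is noted in \cite{RS}, where such $\tau$ are called trivial regulating periods. The functions \eqref{f} below are truncated differences of the slope functions in \cite{Led,Tsu}. Bounding the order of vanishing by compactness, as in Lemma~\ref{flat}, is a standard device; compare \cite{Hoch,RS}. Passing to a thinner digit system to gain separation is familiar for self-similar sets; see, for example, \cite{PS}. The new steps are the simultaneous estimate in Lemma~\ref{sublevel} and the packing argument in Lemma~\ref{packing}.

\section{Proof of Theorem \ref{main}}\label{proof}

Write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$, and let $|E|$ denote Lebesgue measure. The letter $C$ denotes positive constants that depend only on $\phi,b,\lambda$ and the parameters fixed in \S\ref{setup}. By periodicity it suffices to consider the graph over $[0,1]$.

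The upper bound is classical. If $|x-x'|\le b^{-n}$, then
\[
|W(x)-W(x')|\le C\sum_{k<n}\lambda^kb^{k-n}+C\sum_{k\ge n}\lambda^k\le C\lambda^n.
\]
Hence $Cb^n(\lambda b)^n=Cb^{nD}$ squares of side $b^{-n}$ cover the graph, and its dimension is at most $D$.

\subsection{Set-up}\label{setup}
Fix $0<\theta<D-1$. It remains to show that the dimension is at least $1+\theta$. Since $b^\theta<\lambda b$, there is $s\in(0,1)$ with $b^\theta<(\lambda b)^s$. Fix an integer $q\ge1$ so large that
\[
B=b^q,\qquad \Lambda=(\lambda b)^q,\qquad M=\lfloor B^\theta\rfloor+1
\]
satisfy $2M\le\Lambda^s$. In particular $M<\Lambda<B$. Since $B^\theta<M$, we can also fix $\beta\in(1,\Lambda)$ with $(\beta B)^\theta\le M$. For $m\ge1$ let
\[
T_m=\bigl\{d_0+d_1B+\dots+d_{m-1}B^{m-1}:\ d_j\in\Z,\ |d_j|<M,\ d_0\ne0\bigr\}.
\]
No element of $T_m$ is divisible by $B$. For each $\ell\ge0$, the set $T_m$ meets at most $(2M)^\ell\le\Lambda^{s\ell}$ residue classes modulo $B^\ell$.

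For $t\in T_m$ put
\[
F_{m,t}(x)=W(x+tB^{-m})-W(x).
\]
The terms with $n\ge qm$ in the two series cancel. Put $\psi=\phi'$ and $\gamma=1/(\lambda b)<1$. Differentiating the remaining terms and setting $k=qm-n$ gives
\begin{equation}\label{f}
F_{m,t}'(x)=\Lambda^mf_{m,t}(B^mx),\qquad
f_{m,t}(y)=\sum_{k=1}^{qm}\gamma^k\Bigl[\psi\Bigl(\frac{y+t}{b^k}\Bigr)-\psi\Bigl(\frac{y}{b^k}\Bigr)\Bigr].
\end{equation}

\subsection{The functions $f_{m,t}$ vanish to bounded order}

\begin{lemma}\label{flat}
There is an integer $K\ge1$ such that, for all $m\ge K$, $t\in T_m$ and $y\in\R$,
\[
\max_{0\le j\le K}|f_{m,t}^{(j)}(y)|>1/K.
\]
\end{lemma}

\begin{proof}
Suppose that for every $K$ there is a counterexample $(m_K,t_K,y_K)$. Pass to a diagonal subsequence along which $y_K/b^k\to u_k$ and $t_K/b^k\to v_k$ in $\T$, for every $k\ge1$. Since $B\nmid t_K$, we have $v_q\ne0$. Define
\begin{equation}\label{g}
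g(z)=\sum_{k=1}^\infty\gamma^k\bigl[\psi(z/b^k+u_k+v_k)-\psi(z/b^k+u_k)\bigr].
\end{equation}
The series converges uniformly on a complex strip around $\R$, so $g$ is analytic there. By dominated convergence, $g^{(j)}(0)=\lim f_{m_K,t_K}^{(j)}(y_K)=0$ for every $j\ge0$. Hence $g\equiv0$.

On the other hand $\psi(x)=-2\pi\sin2\pi x$, so the $k$th term of \eqref{g} is a sinusoid of frequency $b^{-k}$ and amplitude $4\pi\gamma^k|\sin\pi v_k|$. These frequencies are distinct, so averaging term by term gives
\[
\lim_{R\to\infty}\Bigl|\frac1R\int_0^Rg(z)\,e(-z/b^q)\,dz\Bigr|=2\pi\gamma^q|\sin\pi v_q|\ne0,
\]
a contradiction.
\end{proof}

Fix this $K$. If $t\equiv t'\pmod{B^\ell}$, then the terms of $f_{m,t}$ and $f_{m,t'}$ with $k\le q\ell$ coincide. Summing geometric series, we get a constant $L\ge1$, independent of $m,t,t',\ell$, such that on $\R$, for $0\le j\le K+1$,
\begin{equation}\label{L}
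|f_{m,t}^{(j)}|\le L,\qquad\text{and}\qquad
|f_{m,t}^{(j)}-f_{m,t'}^{(j)}|\le L\Lambda^{-\ell}\quad\text{if }t\equiv t'\pmod{B^\ell}.
\end{equation}

\subsection{At most points, no $f_{m,t}$ is small}

\begin{lemma}\label{sublevel}
There is $\kappa>0$ such that, for all $m\ge K$, all $\delta\in(0,1)$ and all intervals $I$ of length $1$,
\[
\bigl|\{y\in I:\ |f_{m,t}(y)|\le\delta\text{ for some }t\in T_m\}\bigr|\le C\delta^\kappa.
\]
\end{lemma}

\begin{proof}
Put $\eta=(1-s)/3$. For $0\le j<K$ and $0<r<1$ let
\[
Z_j(r)=\bigl\{y\in I:\ |f_{m,t}^{(j)}(y)|\le r\text{ and }|f_{m,t}^{(j+1)}(y)|>r^\eta\text{ for some }t\in T_m\bigr\}.
\]
We claim that $|Z_j(r)|\le Cr^\eta$. We may assume that $r\le r^\eta/2$, since otherwise $r$ is bounded below. Let $\ell$ be the least integer with $L\Lambda^{-\ell}\le r$. Choose one element $t\in T_m$ in each residue class modulo $B^\ell$ that meets $T_m$. This gives at most $\Lambda^{s\ell}\le Cr^{-s}$ functions $w=f_{m,t}^{(j)}$. By \eqref{L}, they satisfy $|w''|\le L$, and $Z_j(r)$ is covered by the sets
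\[
Y_w=\{y\in I:\ |w(y)|\le2r,\ |w'(y)|\ge r^\eta/2\}.
\]
Cut $I$ into at most $Cr^{-\eta}$ intervals of length at most $r^\eta/(4L)$. If one of them meets $Y_w$, then $|w'|\ge r^\eta/4$ throughout it, so the part of it where $|w|\le2r$ has length at most $16r^{1-\eta}$. Therefore
\[
|Z_j(r)|\le Cr^{-s}\cdot r^{-\eta}\cdot r^{1-\eta}=Cr^\eta,
\]
as claimed.

Now put $r_0=\delta$, $r_{j+1}=r_j^\eta$ and $\kappa=\eta^K$, so that $r_0<r_1<\dots<r_K=\delta^\kappa$. We may assume that $\delta^\kappa\le1/K$. Suppose that $y\in I$ and $|f_{m,t}(y)|\le\delta$. The inequality $|f_{m,t}^{(j)}(y)|\le r_j$ holds for $j=0$, and by Lemma~\ref{flat} it fails for some $j\le K$. Looking at the first failure, we see that $y\in Z_j(r_j)$ for some $j<K$. The set in the lemma therefore has measure at most $C(r_1+\dots+r_K)\le CK\delta^\kappa$.
\end{proof}

Apply Lemma~\ref{sublevel} with $\delta=\beta^{-m}$ to each of the $B^m$ unit intervals that make up $[0,B^m]$. By \eqref{f}, for $m\ge K$,
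\[
\bigl|\{x\in\T:\ |F_{m,t}'(x)|\le(\Lambda/\beta)^m\text{ for some }t\in T_m\}\bigr|\le C\beta^{-\kappa m}.
\]
These bounds are summable. So we can fix $m_0\ge K$ such that $(\Lambda/\beta)^{m_0}\ge2$ and the Borel set
\[
G=\bigl\{x\in\T:\ |F_{m,t}'(x)|>(\Lambda/\beta)^m\text{ for all }m>m_0\text{ and all }t\in T_m\bigr\}
\]
has positive measure.

\subsection{Disjoint translates}

\begin{lemma}\label{packing}
Let $0<|h|\le1$ and let $J\subset\R$ be an interval of length $|h|$. Then the set
\[
E=\{x\in G:\ W(x+h)-W(x)\in J\}
\]
has measure at most $C|h|^\theta$.
\end{lemma}

\begin{proof}
Let $n$ be the largest integer with $L|h|(\beta B)^n\le1$. We may assume that $n>m_0$, since otherwise $|h|$ is bounded below. We claim that the $M^{n-m_0}$ translates
\[
E+\sum_{m_0<j\le n}a_jB^{-j},\qquad a_j\in\{0,1,\dots,M-1\},
\]
are pairwise disjoint in $\T$. The lemma follows, because then
\[
|E|\le M^{m_0-n}\le C(\beta B)^{-\theta n}\le C|h|^\theta.
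\]

Suppose that the translates given by two different digit strings meet. Let $m\in(m_0,n]$ be the last position where the strings differ. The two shifts then differ by $tB^{-m}$ with $t\in T_m$, so there are $x,x'\in E$ with $x'=x+tB^{-m}$. By the definition of $E$,
\[
|F_{m,t}(x+h)-F_{m,t}(x)|=\bigl|[W(x'+h)-W(x')]-[W(x+h)-W(x)]\bigr|\le|h|.
\]
However, $x\in G$, and $|F_{m,t}''|\le L(\Lambda B)^m$ by \eqref{f} and \eqref{L}. So Taylor's formula gives
\[
|F_{m,t}(x+h)-F_{m,t}(x)|>|h|(\Lambda/\beta)^m\Bigl(1-\tfrac12L|h|(\beta B)^m\Bigr)\ge\tfrac12|h|(\Lambda/\beta)^m\ge|h|,
\]
a contradiction.
\end{proof}

\subsection{The energy}
Regard $G$ as a subset of $[0,1)$, and let $\mu$ be the image of Lebesgue measure on $G$ under $x\mapsto(x,W(x))$. This is a finite nonzero measure on the graph. By Lemma~\ref{packing}, for each integer $k\ge0$ and each $0<|h|\le1$, the set of $x\in G$ with
\[
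k|h|\le|W(x+h)-W(x)|<(k+1)|h|
\]
has measure at most $C|h|^\theta$. Hence, for $1<\sigma<1+\theta$,
\begin{align*}
\iint\frac{d\mu(z)\,d\mu(z')}{|z-z'|^\sigma}
&\le\int_{-1}^1\int_G\frac{dx\,dh}{\bigl(h^2+|W(x+h)-W(x)|^2\bigr)^{\sigma/2}}\\
&\le C\sum_{k\ge0}(1+k^2)^{-\sigma/2}\int_{-1}^1|h|^{\theta-\sigma}\,dh<\infty.
\end{align*}
By the energy criterion, the graph has Hausdorff dimension at least $\sigma$. Letting $\sigma\uparrow1+\theta$ and then $\theta\uparrow D-1$ proves Theorem~\ref{main}. \qed

\section{General analytic functions}

This section is not needed for Theorem~\ref{main}. It shows that the same proof gives the main theorem of \cite{RS}.

\begin{theorem}[Ren and Shen]\label{analytic}
Let $\phi$ be real analytic and $1$-periodic. Then either $W$ is real analytic, or its graph has Hausdorff dimension $D$. For fixed $b$ and non-constant $\phi$, the first alternative holds for only finitely many $\lambda\in(1/b,1)$.
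\end{theorem}

\begin{proof}
Section~\ref{proof} used the cosine only in the last paragraph of the proof of Lemma~\ref{flat}. So for the dichotomy it suffices to show that $W$ is real analytic if the function $g$ in \eqref{g} vanishes identically. We use the $b$-adic group structure, as Gao and Shen \cite{GS} do for a related transversality problem. By construction, in $\T$ we have
\[
bu_{k+1}=u_k,\qquad bv_{k+1}=v_k,\qquad b^kv_k=0,\qquad v_q\ne0.
\]
The order $N_k$ of $v_k$ therefore divides $b^k$, exceeds $1$ for $k\ge q$, and satisfies $N_k=N_{k+1}/\gcd(N_{k+1},b)$. Thus $N_{k+1}\ge2N_k$ for $k\ge q$, and $N_k\to\infty$.

Let $p$ be an integer not divisible by $b$. Choose $k$ with $N_k>|p|$, so that $e(pv_k)\ne1$. The Fourier coefficients of $\phi$ satisfy $|\widehat\phi(\nu)|\le Ce^{-c|\nu|}$ for some $c>0$. Expanding $\psi$ in its Fourier series therefore writes $g$ as an absolutely convergent sum of exponentials. The exponential $e(pz/b^k)$ arises exactly from the Fourier mode $pb^j$ in the term of index $k+j$, for $j\ge0$. Its total coefficient is
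\[
2\pi ip\,\gamma^ke(pu_k)\bigl(e(pv_k)-1\bigr)\,\Phi_p(1/\lambda),
\qquad\text{where}\quad \Phi_p(\zeta)=\sum_{j\ge0}\widehat\phi(pb^j)\,\zeta^j
\]
is an entire function. This coefficient is the mean value of $g(z)e(-pz/b^k)$ over $\R$. Hence $g\equiv0$ forces $\Phi_p(1/\lambda)=0$ for every such $p$.

Every nonzero integer has the form $\nu=pb^n$ with $b\nmid p$ and $n\ge0$, and the definition of $W$ gives
\begin{equation}\label{What}
\widehat W(pb^n)=\lambda^n\sum_{j=0}^n\widehat\phi(pb^j)\lambda^{-j}.
\end{equation}
Since $\Phi_p(1/\lambda)=0$, we get $\widehat W(\nu)=-\sum_{j\ge1}\lambda^{-j}\widehat\phi(\nu b^j)$. As $|\nu|b^j\ge|\nu|+b^j-1$, it follows that $|\widehat W(\nu)|\le Ce^{-c|\nu|}$. So $W$ is real analytic, and the dichotomy is proved.

Finally, if $\phi$ is not constant, fix $p$ with $b\nmid p$ and $\Phi_p\not\equiv0$. If $W$ is real analytic, then $\lambda^{-n}\widehat W(pb^n)\to0$, so $\Phi_p(1/\lambda)=0$ by \eqref{What}. The entire function $\Phi_p$ does not depend on $\lambda$ and has only finitely many zeros in $[1,b]$.
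\end{proof}

\end{document}
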